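\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
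\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Homology of spaces of curves on quotients of representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Segal's stability theorem for every stack $[U/G]$, where $G$ is a connected reductive group and $U$ is an invariant open cone in a representation, with complement of codimension at least two. Outside a thin set, algebraic maps from a curve of any genus approximate continuous maps in integral homology, in a range which is linear in the distance of the degree from the boundary of the nef cone. The theorem allows conditions on jets, and so applies to moduli of smooth varieties fibred in hypersurfaces of any dimension. The proof matches the Harder--Narasimhan strata of $G$-bundles with the one-parameter subgroups along which a general vector has a limit.
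\end{abstract}

\maketitle

\section{Introduction}

Spaces of algebraic maps from a projective curve $C$ to a variety $X$ are studied in topology, in birational geometry and in connection with Manin's conjecture (cf. \cite{Seg79}, \cite{LT19} and \cite{DLTT25}). For $X=\PP^m$, Segal \cite{Seg79} showed that they have the homology of the spaces of continuous maps in a range which grows with the degree. Cohen, Jones and Segal \cite{CJS00} conjectured that this phenomenon is much more general. In its finite degree form (see \cite[\S 1]{DLTT25}), the problem is to prove such an approximation for classes lying deep in the nef cone of curves. In this article we solve it, after removing a thin set, for quotients of representations of arbitrary connected reductive groups.

Our targets are the stacks
$$\calX=[U/G],\qquad U\subset V,$$
where $V$ is a representation of a connected reductive group $G$, and $U$ is a $G$-stable open cone whose complement has codimension at least two. The basic example is a GIT semistable locus. We allow arbitrary stabilisers and strictly semistable points, so that the GIT moduli stacks of hypersurfaces are included. A map $C\to\calX$ is a $G$-bundle together with a section of the associated vector bundle, and its degree is the topological type $d\in\pi_1(G)$ of the bundle. Choose finitely many generators of the ring of semi-invariants of $V$, and let $\ell(d)$ be the least of their degrees on $d$. If $\calX$ is a projective variety, these generators span its effective cone, and $\ell(d)$ measures the distance from $d$ to the boundary of the nef cone of curves.

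Segal's theorem was extended to Grassmannians by Kirwan \cite{Kir86}. For rational curves it was extended to flag varieties \cite{BHMM94}, to toric varieties \cite{Gue95}, and to a class of varieties with a dense orbit of a solvable group \cite{BHM01}. Das and Tosteson \cite{DT24} reached the quintic del Pezzo surface, and Das, Lehmann, Tanimoto and Tosteson \cite{DLTT25} the quartic ones, in both cases for pointed rational curves and a dense open cone of classes. Weighted projective stacks are treated in \cite{BPS22}. The recent preprint \cite{Sph26} identifies the limit of the spaces of pointed rational curves, under repeated gluing, for rationally connected varieties; that statement gives no range in finite degree. For the sections of one fixed positive vector bundle there is a general h-principle, due to Aumonier \cite{Aum21}. In our setting the bundle varies, and it need not be positive even for a general map.

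Unstable bundles can produce extra components of the space of maps (see Remark \ref{rmk:thin}). As in Manin's conjecture (\cite{Pey03}, \cite{LT19}), we therefore discard a thin set. We construct finitely many finite equivariant morphisms $Y\to V$, each either not surjective or of degree at least two, and write $\Mor^\circ_d(C,\calX)$ for the open substack of maps which lift to none of them. These morphisms depend only on $G$ and $V$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a constant $A$, depending only on $G$, $V$ and the genus of $C$, with the following property. If $n\geq1$ and $\ell(d)\geq An$, then $\Mor^\circ_d(C,\calX)$ is irreducible of the expected dimension, and
$$H_i(\Mor^\circ_d(C,\calX),\ZZ)\longrightarrow H_i(\Map_d(C,U\times_GEG),\ZZ)$$
is an isomorphism for $i<n$. The same holds for pointed maps, if the base point of $\calX$ avoids a fixed closed substack of codimension at least two.
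\end{theorem}

When $G$ acts freely, the right hand side is the homology of the space of continuous maps to $U/G$. We deduce Theorem \ref{thm:main} from Theorem \ref{thm:general}, which also allows a twist by a line bundle and conditions on derivatives. One such condition is the smoothness of the total space of a family of hypersurfaces. Fix $m\geq2$ and $a\geq3$. Let $\calS_d$ be the moduli stack of $\PP^m$-bundles over $C$ equipped with a smooth divisor of relative degree $a$, of topological type $d$, and let $\mathrm{disc}(d)$ be the degree of the discriminant.

\begin{theorem}\label{thm:hyper}
There is a constant $A$, depending only on $m$, $a$ and the genus of $C$, with the following property. If $n\geq1$ and $\mathrm{disc}(d)\geq An$, then the complement $\calS_d^\circ$ of the thin set is irreducible, and in degrees $i<n$ its integral homology is that of the topological model of \S\ref{subsec:model}. If the first order neighbourhood of one smooth fibre is prescribed, the homology in these degrees does not depend on $d$.
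\end{theorem}

We have not tried to optimise $A$, and we make no claim about homotopy groups.

The strategy is to stratify by instability, as Atiyah and Bott \cite{AB83} and Kirwan (\cite{Kir84}, \cite{Kir86}) do. The Harder--Narasimhan type of the bundle is a one-parameter subgroup along which the section has a limit. Outside the thin set, the only strata of small codimension lie near a single subgroup, which is optimal in a sense close to that of Kempf \cite{Kem78}. This is a geometric counterpart of cutting off the cusp in Bhargava's work \cite{Bha10}. The optimal subgroup provides a large vector group acting on each of these strata, and we use it to show that the homology does not depend on a prescribed jet of the section. A modification of the bundle at one point then raises the degree without changing the homology, and after many steps Aumonier's theorem applies.

The sections follow these steps. In Section \ref{sec:background} we introduce the stack of pairs and its topological model, and state the general theorem. Section \ref{sec:oneps} deals with one-parameter subgroups and defines the thin set. In Section \ref{sec:strati} we estimate the Harder--Narasimhan strata (see Proposition \ref{prop:structure}). Section \ref{sec:jet} proves the independence of the jet (see Proposition \ref{prop:jet}), and in Section \ref{sec:homology} we compute the homology.

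\subsection*{Notation and conventions}
The ground field is $\CC$, and $C$ is a smooth connected projective curve of genus $g$. Homology has integral coefficients, and the homology of a stack is that of its homotopy type \cite{Noo12}. A map is \emph{homology $n$-connected} if it is bijective on $H_i$ for $i<n$ and surjective on $H_n$; we always take $n\geq1$. A \emph{constant} is a positive number depending only on $G$, $V$, $g$ and the order $r$ of the jets considered. For real $t$ we put $t_\pm=\max(\pm t,0)$.

\section{Background on pairs and their topological model}\label{sec:background}

\subsection{The stack of pairs}
Let $\hG=G\times\CC^*$, where the second factor acts on $V$ by scalars. Fix a line bundle $\calL$ on $C$. A $G$-bundle $E$ and $\calL$ together form a $\hG$-bundle, and we write $Y_E\to C$ for the bundle associated with a $\hG$-variety $Y$. Thus $V_E$ includes the twist by $\calL$. Let $\calQ=\calQ(d,\calL)$ be the stack of pairs $(E,s)$, with $E$ of topological type $d$ and $s\in H^0(C,V_E)$. Locally it is the zero locus of a section of a vector bundle on a smooth stack, and its expected dimension is
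$$e=\chi(V_E)-\chi(\ad E).$$
For an effective divisor $D$, let $\calQ_D\to\calQ$ be the torsor of trivialisations $\tau$ of $E|_D$. The same subscript is used for substacks of $\calQ$. There is an evaluation map
$$\ev_D\colon\calQ_D\longrightarrow H^0(D,V\otimes\calL),\qquad (E,s,\tau)\longmapsto\tau(s|_D).$$
Deformations along its fibres are governed by the complex $[\ad E\to V_E]\otimes\calO(-D)$. Let $\calN_s$ be the cokernel of $\ad E\to V_E$. The obstruction space is $H^1(\calN_s(-D))$. Where it vanishes, $\calQ$ is smooth of dimension $e$ and $\ev_D$ is smooth.

Choose non-constant $\hG$-semi-invariants $F_i$, finite in number, which generate $\CC[V]^{[G,G]}$. Write $F_i(hv)=\psi_i(h)F_i(v)$. We define $\ell(d,\calL)$ as the minimum of the degrees of the line bundles associated with $(E,\calL)$ by the characters $\psi_i$, and as $+\infty$ if there are no $F_i$. Then $\ell(d,\calL(x))\geq\ell(d,\calL)$ for every $x\in C$.

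\begin{definition}
A \emph{thin map} is a finite $\hG$-equivariant morphism $Y\to V$ from an irreducible variety which is not an isomorphism. Given a finite set $\calY$ of thin maps, $\calQ^\circ\subset\calQ$ is the locus of pairs whose section lifts to $Y_E$ for no $Y\in\calY$.
\end{definition}

A thin map is either not surjective or of degree at least two, because $V$ is normal. Over a normal base, a rational lift to a finite scheme is regular. Hence lifting is a condition at the generic point $\eta$ of $C$. For the same reason the stack of lifts satisfies the valuative criterion of properness over $\calQ$. It is of finite type over $\calQ$, since $Y$ embeds in a representation. So $\calQ^\circ$ is open.

\subsection{The topological model}\label{subsec:model}
Fix $r\geq0$ and a closed subvariety $Z\subset V[z]/z^{r+1}$ of codimension at least two, stable under $\hG(\CC[z]/z^{r+1})$ and under changes of the coordinate $z$. It determines a subset, again denoted $Z$, of each jet bundle $J^rV_E$. A point $x$ is \emph{singular} for $s$ if $j^rs(x)\in Z$.

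Let $K\subset C$ be a compact semialgebraic set. A \emph{marking} $j$ consists of a finite set $S\subset C$, possibly empty, and jets $j_x\in J^r(V\otimes\calL)_x$ for $x\in S$. We require that $j_x\notin Z$ if $x\in K$, and that the value of $j_x$ lies in an open cone $V^\circ\subset V$, to be specified in Definition \ref{def:Y0}. Let
$$\calM_K(j)\subset\calQ^\circ_{(r+1)S}$$
be the stack of triples $(E,s,\tau)$ with evaluation $j$ and no singular point in $K$.

Now fix one bundle $E_0$ of type $d$, trivialised on $(r+1)S$. Let $\Gamma_K(j)$ be the space of continuous sections of $J^rV_{E_0}$ which avoid $Z$ over $K$ and equal $j$ on $S$. Let $\calG_S$ be the group of continuous sections of $J^r(\mathrm{Aut}\,E_0)$ which are trivial on $S$. The \emph{topological model} is the Borel construction
$$\calT_K(j)=\Gamma_K(j)\times_{\calG_S}E\calG_S.$$
It is non-empty and connected, since $Z$ has real codimension at least four. The group of $r$-jets in $G$ is an extension of $G$ by a contractible group. Therefore $\calT_K(j)$ classifies topological $J^rG$-torsors of type $d$, trivialised on $S$, with a section as above. The rule $(E,s,\tau)\mapsto(J^rE,j^rs,\tau)$ defines a comparison map $\calM_K(j)\to\calT_K(j)$.

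\begin{theorem}\label{thm:general}
There are a finite set $\calY_0$ of thin maps and a $G$-stable open cone $V^\circ\subset V$ with complement of codimension at least two, both depending only on $G$ and $V$, and a constant $A$, such that the following holds for every finite $\calY\supset\calY_0$, every $Z$ and every marking. If
$$\ell(d,\calL)\geq A(n+|S|),$$
then $\calM_C(j)$ is an irreducible local complete intersection of the expected dimension, and the map $\calM_C(j)\to\calT_C(j)$ is homology $n$-connected.
\end{theorem}

\subsection{Auxiliary results}
We collect four facts. The first two extend to stacks by applying them to the nerve of a smooth atlas; in the second, the atlas is one of the base and $p$ is representable.

\begin{lemma}\label{lem:lci}
Let $X$ be a complex analytic local complete intersection of pure dimension, and let $Y$ be a closed analytic subset of codimension at least $c$. Then $H_i(X,X\smallsetminus Y)=0$ for $i<c$.
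\end{lemma}

\begin{proof}
Over any field, the constant sheaf shifted by $\dim X$ is perverse, by results of Hamm and L\^e (see \cite[\S 5.1]{Dim04}). So its cohomology with supports in $Y$ vanishes in degrees below $c$.
\end{proof}

\begin{lemma}[cf. \cite{Aum23}]\label{lem:fibrewise}
Let $p\colon X\to B$ be a submersion of manifolds, $T\to B$ a fibration, and $X\to T$ a map over $B$ which is homology $n$-connected on every fibre. Then $X\to T$ is homology $n$-connected.
\end{lemma}

\begin{proof}
By Verdier duality, the relative chains over the open subsets of $B$ are the compactly supported sections of a complex of sheaves. This complex is the cone of a map from $Rp_!\omega_X$ to a locally constant complex. Since $p$ is a submersion, base change identifies its stalk at $b$ with $C_*(T_b,X_b)[\dim B]$. Its cohomology sheaves therefore lie in degrees below $-\dim B-n$, and $R\Gamma_c(B,-)$ has cohomological dimension $\dim B$.
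\end{proof}

\begin{lemma}\label{lem:level}
Let $\calB\subset\Bun_G$ be open and of finite type, and let $x\in C$. If $D$ contains $x$ with large enough multiplicity, the bundles in $\calB$ with a trivialisation on $D$ form a separated algebraic space.
\end{lemma}

\begin{proof}
Take a faithful representation $W$ of $G$, and $D$ with $\mathrm{Hom}(W_E,W_{E'}(-D))=0$ for all $E,E'$ in $\calB$. Then there are no automorphisms. Consider two families over a discrete valuation ring and an isomorphism over its generic point. If the isomorphism had a pole along the closed fibre, its leading coefficient would be a non-zero homomorphism vanishing on $D$. Hence it extends, and so does its inverse.
\end{proof}

\begin{theorem}[Aumonier {\cite[\S 2]{Aum21}}]\label{thm:aumonier}
Let $F$ be a vector bundle on $C$ which is $((N+1)(r+1)-1)$-jet ample, with $N\geq1$. Let $\mathfrak{T}\subset J^rF$ be closed and semialgebraic of real codimension at least four. The jet map, from the holomorphic sections of $F$ whose $r$-jet avoids $\mathfrak{T}$ to the continuous sections of $J^rF\smallsetminus\mathfrak{T}$, is bijective on $H_i$ for $i<N$.
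\end{theorem}

\section{One-parameter subgroups}\label{sec:oneps}

This section concerns only the representation. We attach to each one-parameter subgroup a number which will estimate the codimension of a stratum, and we study the subgroups for which it vanishes.

\subsection{General setting}
Fix a maximal torus and a Borel subgroup of $\hG$. Let $\mathfrak{t}$ be the space of real cocharacters of the torus, with a rational Weyl-invariant inner product. The \emph{class} $\kappa(\lambda)$ of $\lambda\in\mathfrak{t}$ is the linear form which it induces on the characters of $\hG$. An element $\lambda$ grades $V$ and $\hg=\mathrm{Lie}\,\hG$, and we write $V_0$, $V_{\geq t}$, $\hg_{<t}$ and so on for the resulting subspaces. Let $P_\lambda$ be the parabolic subgroup with Lie algebra $\hg_{\geq0}$, and $L_\lambda$ its Levi subgroup. Consider the projective morphism
$$\pi_\lambda\colon\hG\times^{P_\lambda}V_{\geq0}\longrightarrow V$$
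and the finite part $Y_\lambda\to V$ of its Stein factorisation. The hyperplanes orthogonal to the roots $\alpha$ and to the weights $\beta$ of $V$ cut $\mathfrak{t}$ into a finite rational fan, and $\pi_\lambda$ depends only on the relatively open cone containing $\lambda$. Counting weights with multiplicity, put
\begin{equation}\label{eq:phi}
\varphi(\lambda)=\sum_\alpha\pair{\alpha}{\lambda}_--\sum_\beta\pair{\beta}{\lambda}_-=\int_{-\infty}^0\bigl(\dim\hg_{<t}-\dim V_{<t}\bigr)\,dt.
\end{equation}
This function is linear on each cone. We define
$$\Theta=\{\lambda\text{ dominant}:Y_\lambda\to V\text{ is an isomorphism}\},\qquad\Theta_0=\{\lambda\in\Theta:\varphi(\lambda)=0\}.$$
The next lemma is an analogue of the theory of Levi-movable and well-covering pairs, due to Belkale and Kumar \cite{BK06} and to Ressayre \cite{Res10}.

\begin{lemma}\label{lem:theta}
The function $\varphi$ is non-negative on $\Theta$, and both $\Theta$ and $\Theta_0$ are unions of closed cones of the fan. For $\lambda\in\Theta_0$ there is a non-empty $L_\lambda$-stable open set $V_0'\subset V_0$ such that $\pi_\lambda$ maps $\hG\times^{P_\lambda}(V_0'+V_{>0})$ isomorphically onto an open set $U_\lambda\subset V$. The complement of $U_\lambda$ has codimension at least two, and $\pi_\lambda$ is an isomorphism over $U_\lambda$.
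\end{lemma}

\begin{proof}
Let $\lambda\in\Theta$. If $\lambda'$ is in the closure of the cone of $\lambda$, then $\pi_\lambda$ factors through $\pi_{\lambda'}$. So $Y_{\lambda'}\to V$ has a section, and $\lambda'\in\Theta$.

By generic smoothness, some $v\in V_{\geq0}$ satisfies $\hg v+V_{\geq0}=V$. For $t\leq0$ we have $\hg_{\geq t}v\subset V_{\geq t}$, so $\hg/\hg_{\geq t}$ surjects onto $V/V_{\geq t}$. The integrand in (\ref{eq:phi}) is therefore non-negative. This proves the first sentence.

If $\varphi(\lambda)=0$, then $\dim\hg_t=\dim V_t$ for all $t<0$. Thus $\pi_\lambda$ is generically finite, and hence birational. Its Jacobian at $[1,v]$ is the determinant of $\hg/\hg_{\geq0}\to V/V_{\geq0}$, $\xi\mapsto\xi v$. This map is block triangular, and its diagonal blocks depend only on the component of $v$ in $V_0$. Let $V_0'$ be the locus where they are invertible. A proper birational morphism onto $V$ is an isomorphism outside a subset of codimension at least two, and is an open immersion on its \'etale locus. That locus is closed in the irreducible variety $\pi_\lambda^{-1}(U_\lambda)$, being the image of a section, so the two coincide.
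\end{proof}

\begin{lemma}\label{lem:unique}
The map $\kappa$ is injective on $\Theta_0$.
\end{lemma}

\begin{proof}
Let $\lambda,\lambda'\in\Theta_0$ have the same class. The cones are rational, so we may assume that both are integral. Let $W$ be an irreducible representation whose highest weight $\chi$ is a positive multiple of $(\lambda',-)$. We have an equivariant morphism $U_{\lambda'}\to\hG/P_{\lambda'}\to\PP(W)$. The complement of $U_{\lambda'}$ has codimension at least two. So this morphism is given by a polynomial map $\Phi\colon V\to W$, without zeros on $U_{\lambda'}$ and unique up to a scalar. Hence
$$\Phi(hv)=\psi(h)\,h\Phi(v)$$
for a character $\psi$ of $\hG$. A point of the set $V_0'$ attached to $\lambda'$ is fixed by $\lambda'$, and $\Phi$ sends it to a highest weight vector. Therefore $\pair{\psi+\chi}{\lambda'}=0$.

Since $\pi_\lambda$ is surjective, there is a vector $v$ with $\Phi(v)\neq0$ such that $\lambda(z)v$ has a limit as $z\to0$. So some weight $\omega$ of $W$ satisfies $\pair{\psi+\omega}{\lambda}\geq0$. As $\lambda$ is dominant, $\pair{\psi+\chi}{\lambda}\geq0$. But $\pair{\psi}{\lambda}=\pair{\psi}{\lambda'}$, and we obtain $(\lambda',\lambda-\lambda')\geq0$. Adding the symmetric inequality gives $\|\lambda-\lambda'\|^2\leq0$.
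\end{proof}

\begin{remark}
The proof shows that an element of $\Theta_0$ is the shortest dominant $\lambda$ of its class for which $\pi_\lambda$ is surjective. It plays the role of the optimal subgroup indexing a stratum in \cite{Kem78} and \cite{Kir84}.
\end{remark}

Let $f$ be a non-negative linear function on a polyhedral cone. Writing a point $x$ of the cone in terms of generators, and dropping those on which $f$ is positive, we find
\begin{equation}\label{eq:cone}
\mathrm{dist}(x,\{f=0\})\leq c\,f(x),
\end{equation}
where the zero set is taken in the cone and $c$ does not depend on $x$.

\begin{prop}\label{prop:lipschitz}
There is a constant $c_1$ such that, for all $\nu,\nu'\in\Theta$,
$$\mathrm{dist}(\nu,\Theta_0)\leq c_1\varphi(\nu),\qquad\|\nu-\nu'\|\leq c_1\bigl(\varphi(\nu)+\varphi(\nu')+\|\kappa(\nu)-\kappa(\nu')\|\bigr).$$
\end{prop}

\begin{proof}
The first estimate is (\ref{eq:cone}). For the second, use a polyhedral norm on classes, and subdivide $\Theta\times\Theta$ into cones on which the bracket is linear. Its zero set lies in the diagonal by Lemma \ref{lem:unique}, and (\ref{eq:cone}) applies again.
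\end{proof}

\subsection{Charts}
A \emph{chart} is an element $\lambda\in\Theta_0$ with $\pair{\psi_i}{\lambda}>0$ for all $i$.

\begin{prop}\label{prop:chart}
Let $\lambda$ be a chart. Then $L_\lambda$ has a dense orbit $O=L_\lambda v_0$ in $V_0'$. Let $H$ be the stabiliser in $P_\lambda$ of the affine space $v_0+V_{>0}$.
\begin{enumerate}[(i)]
\item The open set $\Omega_\lambda=\hG\times^H(v_0+V_{>0})\subset U_\lambda$ has complement of codimension at least two in $V$.
\item The group $H$ is connected. There is a cocharacter $\mu$ of $L_\lambda$ which fixes $v_0$ and has the form $\mu(z)=(\mu'(z),z)$, with $\mu'$ trivial in $\pi_1(G)$.
\item The map $G\times(v_0+V_{>0})\to\Omega_\lambda$ is a torsor under $G\cap H$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $V_0'$ contains an $L_\lambda$-stable divisor. It induces a $\hG$-stable divisor of $U_\lambda$, whose closure in $V$ is defined by a non-constant semi-invariant not vanishing identically on $V_0$. The character of this semi-invariant is orthogonal to $\lambda$. It is also a non-empty sum of the $\psi_i$, which is a contradiction. So every $L_\lambda$-invariant rational function on $V_0'$ is constant. By Rosenlicht's theorem there is a dense orbit, and its complement in $V_0'$ contains no divisor. This proves (i).

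By (i), $\Omega_\lambda$ is simply connected, and it is homotopy equivalent to $\hG/H$. Hence $H$ is connected and $\pi_1(H)$ surjects onto $\pi_1(\hG)=\pi_1(G)\times\ZZ$. Now $H$ is the product of the stabiliser of $v_0$ in $L_\lambda$ and the unipotent radical of $P_\lambda$, and every loop in a connected linear algebraic group is homotopic to a cocharacter. This gives (ii). In particular $\hG=GH$, which implies (iii).
\end{proof}

Only finitely many cones contain a chart. We fix $v_0$ and $\mu$ for each of them.

\begin{definition}\label{def:Y0}
Let $V^\circ$ be the intersection of the sets $\Omega_\lambda$ over all charts. Let $\calY_0$ consist of the irreducible components of $V\smallsetminus V^\circ$ and of the maps $Y_\lambda\to V$ with $\lambda$ dominant and not in $\Theta$. From now on $\calY$ is a finite set of thin maps containing $\calY_0$.
\end{definition}

\section{Harder--Narasimhan stratification}\label{sec:strati}

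Here we show that, outside a substack of large codimension, $\calQ^\circ$ is described by a single chart.

\subsection{General setting}
We use the following standard facts (see \cite[\S 10]{AB83}, \cite{RR84} and \cite{Sch15}). The $\hG$-bundle $(E,\calL)$ has a \emph{type} $\nu$, a dominant element of a fixed lattice in $\mathfrak{t}$, whose class is determined by $(d,\calL)$. It has a canonical reduction to $P_\nu$. The bundle associated with a $P_\nu$-module is filtered by semistable bundles, whose slopes are the weights of $\nu$ on the module. The bundles $E$ of type $\nu$ form a locally closed substack of $\Bun_G$ of finite type, over which the reduction exists in the family. Its dimension is
$$(g-1)\dim(P_\nu\cap G)-\sum_\alpha\pair{\alpha}{\nu}_-.$$
The function $\|\nu\|$ is upper semicontinuous.

Let $\calQ^\nu\subset\calQ$ be the stratum of pairs of type $\nu$.

\begin{lemma}\label{lem:dimension}
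There is a constant $c_0$ with $\dim\calQ^\nu\leq e-\varphi(\nu)+c_0$. If $\calQ^\nu$ meets $\calQ^\circ$, then $\nu\in\Theta$.
\end{lemma}

\begin{proof}
A semistable bundle of slope $t$ has no sections if $t<0$, and otherwise $h^0$ is at most $t+1$ times its rank. Hence $h^0(V_E)\leq\sum_\beta\pair{\beta}{\nu}_++\dim V$. The estimate follows, because $e=\sum_\beta\pair{\beta}{\nu}+(1-g)(\dim V-\dim G)$. Moreover, every section lies in the subbundle on which the weights of $\nu$ are non-negative. So it lifts along $\pi_\nu$, and hence to $Y_\nu$.
\end{proof}

We also need a geometric form of Hilbert's irreducibility theorem.

\begin{lemma}\label{lem:hilbert}
Let $F$ be a vector bundle on $C$ with all Harder--Narasimhan slopes at least $2k+4g$, where $k\geq1$ is an integer. Let $Y\to F_\eta$ be a finite morphism. Assume that it is not surjective, or that it has degree at least two and $Y$ is geometrically integral. Then every subvariety $\Xi\subset H^0(F)$ consisting of sections which lift to $Y$ has codimension at least $k$.
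\end{lemma}

\begin{proof}
We may assume that $\Xi$ is irreducible. Choose a hypersurface $B\subset F_\eta$ outside which $Y$ is \'etale (and possibly empty), and a line bundle $N$ of degree $b=2k+2g$. Since $F\otimes N^{-1}$ is globally generated, the maps $N\to F$ give a Zariski dense set of directions in $F_\eta$. Take a general such map and a general $s\in\Xi$. The codimension of $\Xi$ is at least the codimension at $s$ of its intersection with $s+H^0(N)$, and $h^0(N)\geq b+1-g$.

If $s$ lies in $B$, then so does all of $\Xi$. The line $s+N_\eta$ is not contained in $B$, so the intersection is finite, and we are done.

Otherwise $Y$ has degree $m\geq2$. A general line through $s$ is transverse to the union of $B$ and the hyperplane at infinity. By Zariski's theorem on fundamental groups of hypersurface complements, the covering stays geometrically connected over this line. We obtain a smooth connected projective surface $X\to C$ with a map of degree $m$ to $\PP(N\oplus\calO)$. Each $t\in H^0(N)$ with $s+t\in\Xi\smallsetminus B$ lifts to a section $\Gamma\subset X$. Let $M$ be the pullback to $X$ of the graph of $t$. Then $M^2=mb$ and $M\cdot\Gamma=b$, and $M-m\Gamma$ has degree zero on the fibres of $X\to C$. By the Hodge index theorem,
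$$0\geq(M-m\Gamma)^2=m^2\Gamma^2-mb.$$
So $\Gamma^2\leq b/2$, and $\Gamma$ moves in a family of dimension at most $b/2+1$. The codimension is therefore at least $b/2-g=k$.
\end{proof}

\subsection{Stratification for pairs}

\begin{definition}\label{def:adapted}
Let $k\geq1$ be an integer. A chart $\lambda$ is \emph{$k$-adapted} to $(d,\calL)$ if there is a finite set $\Sigma$ of types for $(d,\calL)$ such that:
\begin{enumerate}[(i)]
\item $\Sigma$ contains every type $\nu\in\Theta$ with $\varphi(\nu)\leq k+c_0$;
\item if $\nu\in\Sigma$ and $\gamma$ is a root or a weight with $\pair{\gamma}{\lambda}\neq0$, then $\pair{\gamma}{\nu}$ has the same sign as $\pair{\gamma}{\lambda}$ and absolute value at least $2k+4g$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:exists}
There is a constant $A_1$ with the following property. If $\ell(d,\calL)\geq A_1k$ and $\calQ^\circ(d,\calL(x))$ is non-empty, then some chart is $k$-adapted to both $(d,\calL)$ and $(d,\calL(x))$.
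\end{prop}

\begin{proof}
Every component of $\calQ^\circ(d,\calL(x))$ has at least the expected dimension. By Lemma \ref{lem:dimension}, its generic type lies in $\Theta$ and has $\varphi\leq c_0$. Proposition \ref{prop:lipschitz} then gives $\lambda_1\in\Theta_0$, at bounded distance from this type, and a constant $c_2$ such that all types in Definition \ref{def:adapted}(i), for either line bundle, lie within $c_2k$ of $\lambda_1$. In each case let $\Sigma$ be the set of types in this ball.

Let $w$ be the number of roots and weights, and let $b>1$ be a constant. Among the intervals $(b^ik,b^{i+1}k]$ with $0\leq i\leq w$ there is one, say $(\rho,b\rho]$, which contains none of the numbers $|\pair{\gamma}{\lambda_1}|$. Call $\gamma$ small if $|\pair{\gamma}{\lambda_1}|\leq\rho$. Apply (\ref{eq:cone}) to the smallest closed cone containing $\lambda_1$, and to the sum of the functions $|\pair{\gamma}{-}|$ over the small $\gamma$. We obtain $\lambda\in\Theta_0$ in this cone, orthogonal to all small $\gamma$, with $\|\lambda-\lambda_1\|$ at most a constant times $\rho$.

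If $\pair{\gamma}{\lambda}\neq0$, then $\pair{\gamma}{\lambda_1}$ has the same sign and absolute value greater than $bk$. So (ii) holds if $b$ is large enough. Finally, $\kappa(\lambda)$ differs from the class of $(d,\calL)$ by at most a constant times $k$. Hence $\lambda$ is a chart if $A_1$ is large enough.
\end{proof}

Suppose that $\lambda$ is $k$-adapted. In what follows, all gradings refer to $\lambda$. For $\nu\in\Sigma$, let $\calW^\nu\subset\calQ^\nu$ be the open substack where the generic value of $s$ lies in $\Omega_\lambda$. It contains $\calQ^\nu\cap\calQ^\circ$.

By (ii) we have $P_\nu\subset P_\lambda$, so a bundle of type $\nu$ is reduced to $P_\lambda$. The slopes of $(V/V_{\geq0})_E$ are negative, so $s$ is a section of $(V_{\geq0})_E$. We denote by $s_0$ its image in $(V_{\geq0}/V_{>0})_E$. The slopes of $(V_{>0})_E$ are at least $2k+4g$, whence
\begin{equation}\label{eq:vanishing}
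H^1\bigl((V_{>0})_E(-D)\bigr)=0\qquad\text{if }\deg D\leq k.
\end{equation}

Let $\calU\subset\calQ^\circ$ be the open substack of finite type defined by the following conditions: the norm of the type is at most the largest norm in $\Sigma$; the group $H^1(\calN_s(-D))$ vanishes for all effective $D$ of degree at most $k$; and $s$ has finitely many singular points. Put $k_1=\lfloor k/(r+1)\rfloor$. We say that $k$ is \emph{large for $(D,n)$} if
$$k_1\geq(\dim V+1)\deg D+2n+3.$$

\begin{prop}\label{prop:structure}
Let $\lambda$ be $k$-adapted.
\begin{enumerate}[(i)]
\item The stack $\calU$ is smooth of dimension $e$, and $\ev_D$ is smooth on $\calU_D$ if $\deg D\leq k$.
\item The stacks $\calQ^\nu\cap\calQ^\circ$ with $\nu\notin\Sigma$, and $\calW^\nu\smallsetminus\calU$ with $\nu\in\Sigma$, have dimension at most $e-k_1$. Hence so does $\calQ^\circ\smallsetminus\calU$.
\item Let $k$ be large for $(D,n)$, and let $B\subset H^0(D,V\otimes\calL)$ be a smooth subvariety. Its preimage in $\calQ^\circ_D$ is a local complete intersection of the expected dimension, in which $\calU_D$ is dense. Intersecting an analytic open substack of this preimage with $\calU_D$ does not change $H_i$ for $i\leq n$.
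\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from the definition. The case $\nu\notin\Sigma$ of (ii) follows from Lemma \ref{lem:dimension}.

Let $\nu\in\Sigma$ and $(E,s)\in\calW^\nu$. Since $\pi_\lambda$ is an isomorphism over $\Omega_\lambda$, the generic value of $s_0$ lies in $O$. By Proposition \ref{prop:chart}(iii), the map $(V_{>0})_E\to\calN_s$ is generically surjective. So (\ref{eq:vanishing}) shows that the first two conditions defining $\calU$ hold on all of $\calW^\nu$. In particular $\dim\calW^\nu\leq e$. By evaluating $r$-jets at $k_1$ points, we see that the pairs which are singular everywhere form a substack of dimension at most $e-2k_1$.

It remains to bound the pairs which lift to some $Y\in\calY$. Over the geometric generic point of $C$, the affine space $s+(V_{>0})_E$ is identified with $v_0+V_{>0}$. Let $Y'$ be the preimage of $v_0+V_{>0}$ in $Y$, so that $Y|_{\Omega_\lambda}=\hG\times^HY'$. If $Y\to V$ is not surjective, neither is $Y'\to v_0+V_{>0}$. Otherwise $Y'$ is integral, because $H$ is connected, and it has degree at least two. By Lemma \ref{lem:hilbert}, the sections which lift have codimension at least $k$ in each space $s+H^0((V_{>0})_E)$. This proves (ii).

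In (iii), all components of the preimage have at least the expected dimension, and its intersection with $\calU_D$ is smooth of that dimension. By (ii), the dimension of the rest is smaller by at least $k_1-\deg D\cdot\dim V\geq n+2$. We conclude by Lemma \ref{lem:lci}.
\end{proof}

\section{Variation of a jet}\label{sec:jet}

Fix $K$, a marking $j$ on $S$, a point $x_0\in S\smallsetminus K$ and an integer $N\geq r+1$. Choose a coordinate $z$ at $x_0$, and trivialise $\calL$ near $S$. Put
$$S_1=S\smallsetminus\{x_0\},\qquad D=Nx_0+(r+1)S_1.$$
For a chart $\lambda$, let $J\subset V[z]/z^N$ be the set of jets with value in $\Omega_\lambda$. For $B\subset J$, let $\calF(B)\subset\calQ^\circ_D$ be the stack of triples with no singular point in $K$, whose evaluation equals $j$ on $S_1$ and lies in $B$ at $x_0$. The aim of this section is the following statement.

\begin{prop}\label{prop:jet}
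Suppose that $\lambda$ is $k$-adapted, with $k$ large for $(D,n)$. Let $B\subset J$ be a complex affine subspace and $y\in B$. Then $\calF(y)\to\calF(B)$ is bijective on $H_i$ for $i\leq n$.
\end{prop}

\subsection{Incidence spaces}
By Proposition \ref{prop:structure}(iii) we may work inside $\calU_D$. We may also take $\tau$ to be a trivialisation on a large multiple $D'$ of $D$, since this replaces each stack by a torsor under a unipotent group. By Lemma \ref{lem:level}, all stacks below are then separated algebraic spaces.

Let $\HH\subset J$ be a closed half-space of a real affine subspace of positive dimension. Let $X$ be the space of triples in $\calU_{D'}$ whose evaluation equals $j$ on $S_1$ and lies in $\HH$ at $x_0$. It is an oriented manifold with boundary; let $q$ be its real dimension. For $p\geq0$, let $I_p$ be the space of points of $X$ together with a set of $p$ singular points in $K$, and let $\epsilon$ be its sign local system. These singular points lie outside $S$, by the definition of a marking.

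\begin{lemma}\label{lem:incidence}
For $p\leq n+1$ we have $H^i_c(I_p,\epsilon)=0$ if $i\geq q-2n-2$.
\end{lemma}

\begin{proof}
Stratify $I_p$ by the type $\nu$. For $\nu\in\Sigma$, the stratum is open in the space $I_p^\nu$ defined in the same way with $\calW^\nu$ in place of $\calU$. By Proposition \ref{prop:structure}(ii), its complement in $I^\nu_p$ has real dimension at most
$$q-2(k_1-\deg D\cdot\dim V)+2p\leq q-2n-4,$$
and so have the strata with $\nu\notin\Sigma$. It is therefore enough to show that $H_c^*(I_p^\nu,\epsilon)=0$.

By Proposition \ref{prop:chart}(iii) and the contractibility of $\HH$, there is a continuous map $\HH\to G(\calO_{D'})$ which carries the prescribed evaluations into $v_0+V_{>0}\otimes\calO_D$. Changing $\tau$ by this map, we may assume that the evaluation over $y\in\HH$ is $v_0+w(y)$, with $w(y)\in V_{>0}\otimes\calO_D$. Since $\pi_\lambda$ is an isomorphism over $\Omega_\lambda$, this forces $\tau|_D$ to be compatible with the reduction to $P_\lambda$.

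Let $R$ be the space of the following data:
\begin{enumerate}[(a)]
\item a bundle $E$ of type $\nu$, with a trivialisation $\tau$ which is compatible on $D$ with the reduction;
\item a section $s_0$ of $(V_{\geq0}/V_{>0})_E$ with $\tau(s_0|_D)=v_0$;
\item a set of $p$ points $x_i\in K\smallsetminus S$, and at each of them an $r$-jet of $(V_{\geq0})_E$ which lies in $Z$ and lifts the jet of $s_0$.
\end{enumerate}
None of these involves $y$. We have a map $I_p^\nu\to\HH\times R$, whose fibre consists of the lifts of $s_0$ with given restriction to $D+(r+1)\sum x_i$. This divisor has degree at most $k$. By (\ref{eq:vanishing}), the map is a bundle of complex affine spaces. Since $\epsilon$ comes from $R$ and $H_c^*(\HH)=0$, the K\"unneth formula gives the claim.
\end{proof}

\subsection{Removing the singular sections}
We use a sheaf-theoretic form of Vassiliev's resolution \cite{Vas92}.

\begin{proof}[Proof of Proposition \ref{prop:jet}]
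Let $u\colon X'\to X$ be the inclusion of the triples with no singular point in $K$. The projection $I_1\to X$ is proper with finite fibres. Let $\calA$ be the direct image of $\ZZ$. The exterior product with $1\in\calA$ defines a complex $\Lambda^\bullet\calA$. Its stalk at a triple is the augmented cochain complex of the simplex on the singular points in $K$, so it is a resolution of $u_!\ZZ$. Antisymmetrisation identifies $\Lambda^p\calA$ with the direct image with proper supports of $\epsilon$ along $I_p\to X$. Truncating, we have an exact sequence
$$0\to u_!\ZZ\to\Lambda^0\calA\to\dots\to\Lambda^{n+1}\calA\to\mathcal{C}\to0,$$
where the stalks of $\mathcal{C}$ vanish unless there are $n+2$ singular points in $K$.

By Proposition \ref{prop:structure}(i), each of these points imposes at least four real conditions, and it moves in at most two real dimensions. So the support of $\mathcal{C}$ is semialgebraic of dimension at most $q-2(n+2)$, and $H_c^{i-n-2}(X,\mathcal{C})=0$ for $i\geq q-n-1$. Together with Lemma \ref{lem:incidence}, this gives $H^i_c(X')=0$ for $i\geq q-n-1$. By Poincar\'e--Lefschetz duality,
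$$H_i(X',\partial X')=0\qquad\text{for }i\leq n+1.$$

Now let $B_1\subset B_2\subset B$ be real affine subspaces, with $B_1$ a hyperplane of $B_2$. Apply this vanishing to the two half-spaces bounded by $B_1$. By excision, the inclusion of the part over $B_1$ in the part over $B_2$ is bijective on $H_i$ for $i\leq n$. A complete flag from $y$ to $B$ finishes the proof.
\end{proof}

\section{Homology of the stack of non-singular pairs}\label{sec:homology}

This section proves Theorem \ref{thm:general}. We first treat the case in which one marked point lies outside $K$.

\begin{prop}\label{prop:marked}
There is a constant $A_2$ such that $\calM_K(j)\to\calT_K(j)$ is homology $n$-connected whenever $S\not\subset K$ and $\ell(d,\calL)\geq A_2(n+|S|)$.
\end{prop}

We keep the notation of Section \ref{sec:jet}. The coordinate $z$ trivialises each of the bundles $\calL(ux_0)$ near $x_0$, so $j$ is a marking for all of them. We prove the proposition for $\calL(ux_0)$ by descending induction on $u\geq0$.

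\subsection{Very positive twists}

\begin{lemma}\label{lem:base}
For fixed $d$, $\calL$, $K$, $j$ and $n$, the comparison map for $\calL(ux_0)$ is homology $n$-connected if $u\gg0$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the central element of $\mathfrak{t}$ with the class of $(d,\calL(ux_0))$. For $u\gg0$ all weights of $V$ are positive on $\lambda$, so $\lambda$ is a chart with $\Omega_\lambda=V$. Fix $k$ large for $((r+1)S,n)$. Let $\Sigma$ be the set of types in a ball about $\lambda$ of fixed radius at least $c_1(k+c_0)$. By Proposition \ref{prop:lipschitz}, $\lambda$ is $k$-adapted for $u\gg0$.

Let $\calB$ be the stack of $G$-bundles with type in $\Sigma$, trivialised on $(r+1)S$. It is of finite type and independent of $u$. It is open in the stack of all such trivialised bundles, which is smooth and has the homotopy type $B\calG_S$ (\cite{AB83}, \cite{Tel98}). If the radius is large enough, its complement has large codimension, and $\calB\to B\calG_S$ is $n$-connected.

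Let $\calM'\to\calB$ be the stack of all sections with evaluation $j$ and no singular point in $K$, thin or not. For $u\gg0$ it is open in a bundle of affine spaces. By Proposition \ref{prop:structure}, both $\calM'$ and $\calM_K(j)$ have the homology of their common intersection with $\calU_{(r+1)S}$ in degrees at most $n$. By Lemma \ref{lem:fibrewise}, it remains to compare the fibre of $\calM'$ over a bundle $E$ with $\Gamma_K(j)$.

Choose one section $s_*$ with evaluation $j$, and put $F=V_E(-(r+1)S)$. The map $t\mapsto s_*+t$ induces an affine map $J^rF\to J^rV_E$, which is bijective outside $S$ and constant with value $j_x$ over $x\in S$. So the preimage $\mathfrak{T}$ of $Z|_K$ is closed and semialgebraic of real codimension at least four. For $u\gg0$, uniformly on $\calB$, Theorem \ref{thm:aumonier} compares our fibre with the continuous sections of $J^rF\smallsetminus\mathfrak{T}$ in degrees at most $n$.

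The latter space is the preimage of the open set $\Gamma_K(j)\subset\Gamma_\varnothing(j)$ under a continuous affine map of Banach spaces with dense image. By a theorem of Palais \cite{Pal66}, such a preimage is weakly equivalent to the open set itself.
\end{proof}

\subsection{Lowering the twist}

\begin{proof}[Proof of Proposition \ref{prop:marked}]
Let $b$ be an integer greater than the absolute values of all the weights on $V$ of the finitely many cocharacters $\mu$ of Proposition \ref{prop:chart}. Take $N=\max(2b,r+1)$, and let $k$ be the least integer which is large for $(D,n)$. It is at most a constant times $n+|S|$, so we can choose $A_2$ to ensure $\ell(d,\calL)\geq A_1k$. This inequality persists for all $\calL(ux_0)$ with $u\geq0$. By Lemma \ref{lem:base}, it suffices to deduce the statement for $\calL$ from the statement for $\calL(x_0)$. We put a prime on the stacks and spaces attached to $\calL(x_0)$.

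The statement for $\calL(x_0)$ implies that $\calQ^\circ(d,\calL(x_0))$ is non-empty. So Proposition \ref{prop:exists} gives a chart $\lambda$ which is $k$-adapted to both line bundles.

Let $\calT$ be defined like $\calT_K(j)$, with the same group $\calG_S$, but without prescribing the value at $x_0$. The inclusion $\calT_K(j)\to\calT$ is a weak equivalence, because $x_0\notin K$. Consider, for a complex affine subspace $B\subset J$, the assertion
\begin{equation}\label{eq:assertion}
\calF(B)\longrightarrow\calT\text{ is homology $n$-connected.}
\end{equation}
The complement of $J$ has codimension at least two, so any two points of $J$ are joined by a chain of two complex lines contained in $J$. By Proposition \ref{prop:jet}, assertion (\ref{eq:assertion}) holds for every $B$ as soon as it holds for one. When $B$ is the space of jets extending $j_{x_0}$, it is equivalent to the statement for $\calL$. The same remarks apply to $\calF'$ and $\calT'$, for which the assertion is known.

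We now compare two particular subspaces. Put $\Lambda=z^bV[[z]]$. Both $\Lambda$ and $\mu(z)\Lambda$ lie between $z^NV[[z]]$ and $zV[[z]]$, so they define affine subspaces
$$B=v_0+\Lambda,\qquad B'=v_0+\mu(z)\Lambda$$
of $J$. Take a triple in $\calF(B)$ and extend $\tau$ to the formal disc at $x_0$. Define $E'$ to be $E$ outside $x_0$, glued so that $\tau'=\mu'(z)\tau$ is a trivialisation on the formal disc. It has type $d$, since $\mu'$ is trivial in $\pi_1(G)$. As a section for $E'$ and $\calL(x_0)$, the section $s$ has the expansion
$$z\,\mu'(z)\tau(s)=\mu(z)\tau(s)\in v_0+\mu(z)\Lambda.$$
The construction is reversible. It changes nothing at the generic point, on $K$ or on $S_1$, and so it preserves the remaining conditions.

Let $G_M\subset G[[z]]$ be the congruence subgroup of level $M$. For $M\gg0$, both $G_M$ and $\mu'G_M\mu'^{-1}$ have finite codimension in the pro-unipotent group $G_N$. Dividing the two sides by these groups gives one stack which maps to both $\calF(B)$ and $\calF'(B')$ as a bundle of affine spaces. Hence $\calF(B)\simeq\calF'(B')$.

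Finally, let $\DD$ be a small closed disc about $x_0$, disjoint from $K\cup S_1$. Up to contractible choices, $\calT$ and $\calT'$ both classify the topological data outside $\DD$ together with a trivialisation along $\partial\DD$. Changing this trivialisation by $\mu'$ gives an equivalence $\calT\simeq\calT'$. It is compatible with the previous one. Indeed, a formal trivialisation modulo $G_M$ is represented by a holomorphic trivialisation on $\DD$, and the group of ambiguities is contracted by rescaling $z$. Thus (\ref{eq:assertion}) for $\calF'(B')$ implies (\ref{eq:assertion}) for $\calF(B)$.
\end{proof}

Taking $K=\varnothing$ and $S$ a point, we see that $\calQ^\circ(d,\calL)$ is non-empty if $\ell(d,\calL)\geq2A_2$. By Proposition \ref{prop:exists}, a $k$-adapted chart therefore exists whenever $\ell(d,\calL)$ exceeds a constant times $k$.

\subsection{The whole curve}
In the next two proofs we take $k$ to be a sufficiently large constant times $n+|S|$. Using Proposition \ref{prop:structure}(iii), we replace every stack of triples by its part lying over $\calU$. All evaluation maps which occur are then smooth.

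\begin{prop}\label{prop:proper}
There is a constant $A_3$ such that $\calM_K(j)\to\calT_K(j)$ is homology $n$-connected whenever $K\neq C$ and $\ell(d,\calL)\geq A_3(n+|S|)$.
\end{prop}

\begin{proof}
Choose a set $S_0$ of $n+1$ points outside $K\cup S$. For non-empty $I\subset S_0$, let $\calM^I\subset\calM_K(j)$ and $\calT^I\subset\calT_K(j)$ be the open sets where the values at the points of $I$ lie in $V^\circ$. Add trivialisations on $(r+1)I$. The resulting torsors map to the manifold of $r$-jets at $I$ with values in $V^\circ$. The first map is a submersion of manifolds, after enlarging the trivialisation as in Lemma \ref{lem:level}, and the second is a fibration. On the fibres we find the comparison maps for markings on $S\cup I$. By Proposition \ref{prop:marked} and Lemma \ref{lem:fibrewise}, the map of torsors is homology $n$-connected. Passing to Borel constructions, so is $\calM^I\to\calT^I$.

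By the Mayer--Vietoris spectral sequence, the same holds for $\bigcup\calM^I\to\bigcup\calT^I$. The complements of these unions are defined by requiring all $n+1$ values to lie outside $V^\circ$. They have real codimension at least $4(n+1)$, so removing them does not change $H_i$ for $i\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $f$ be a non-constant rational function on $C$, and put $w=2n+2$. Cover $C$ by the compact bands
$$K_i=\left\{\frac{i-1}{w}\leq\frac{|f|^2}{1+|f|^2}\leq\frac{i}{w}\right\},\qquad1\leq i\leq w.$$
Each point lies in at most two bands, and the overlaps have real dimension at most one. Suppose that a section has a singular point in every band, and choose a minimal set of singular points meeting all the bands. If $p_1$ of them lie in one band and $p_2$ in two, then $p_1+p_2\leq w\leq p_1+2p_2$. These points lie outside $S$. So such sections have real codimension at least
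$$4(p_1+p_2)-2p_1-p_2\geq\tfrac32w=3n+3.$$
This holds in $\calM_\varnothing(j)$ by the smoothness of evaluation, and for families in $\Gamma_\varnothing(j)$ by transversality. Hence the pairs
$$\Bigl(\calM_\varnothing(j),\bigcup_i\calM_{K_i}(j)\Bigr),\qquad\Bigl(\calT_\varnothing(j),\bigcup_i\calT_{K_i}(j)\Bigr)$$
have no homology in degrees at most $3n+2$.

For $I\subset\{1,\dots,w\}$, put $K_I=\bigcup_{i\in I}K_i$. Let $R_I$ be the cone of the map on chains induced by $\calM_{K_I}(j)\to\calT_{K_I}(j)$. By Mayer--Vietoris, the total complex $\bigoplus_IR_I[|I|]$ is quasi-isomorphic to the cone of the map between the two pairs above. So it has no homology in degrees at most $3n+2$. The proper subsets $I$ span a subcomplex, and for them $K_I\neq C$. By Proposition \ref{prop:proper}, applied with $3n+1$ in place of $n$, this subcomplex has no homology in degrees at most $3n+1$. The quotient $R_{\{1,\dots,w\}}[w]$ therefore has none in degrees at most $3n+2=w+n$. This says that $\calM_C(j)\to\calT_C(j)$ is homology $n$-connected.

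In particular, the part of $\calM_C(j)$ over $\calU$ is non-empty and connected. It is smooth and dense, and $\calM_C(j)$ is a local complete intersection of the expected dimension, by Proposition \ref{prop:structure}. So $\calM_C(j)$ is irreducible.
\end{proof}

\subsection{Maps to quotients and families of hypersurfaces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:general} with $\calL=\calO_C$, $r=0$, $Z=V\smallsetminus U$ and $|S|\leq1$. Then $\calM_C(j)$ is $\Mor_d^\circ(C,\calX)$ and $\calT_C(j)\simeq\Map_d(C,U\times_GEG)$, or their pointed versions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyper}]
Take $G=\GL_{m+1}/\mu_a$, $V=\mathrm{Sym}^a\CC^{m+1}$, $\calL=\calO_C$ and $r=1$. A $G$-bundle is a $\PP^m$-bundle with a line bundle of relative degree $a$. Let $Z$ be the set of jets $F+zF'$ such that $F'$ and all partial derivatives of $F$ have a common zero in $\PP^m$. Each point of $\PP^m$ imposes $m+2$ conditions, so $Z$ is closed of codimension at least two. A section avoids $Z$ exactly when it defines a smooth divisor, and in particular $Z$ has the required invariance. The character group of $G$ has rank one, so $\ell(d)$ is a fixed positive multiple of $\mathrm{disc}(d)$ when the latter is positive. Thus Theorem \ref{thm:general} applies.

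If $\lambda$ is a chart, the central element of the same class has positive weights on $V$ and lies in $\Theta_0$. It equals $\lambda$ by Lemma \ref{lem:unique}. Hence $V^\circ=V$, and the first order neighbourhood of any smooth fibre is a marking $j$. The space $\calT_C(j)$ is then a component of the space of pointed sections of a bundle over $C$ whose fibre is simply connected with second homotopy group $\pi_1(G)$. This group acts on the pointed sections by homotopy equivalences, through pinching at the marked point, and permutes the components transitively. So the homotopy type of $\calT_C(j)$ does not depend on $d$.
\end{proof}

\begin{remark}\label{rmk:thin}
Without the removal of a thin set, $\calS_d$ need not be irreducible. Take $C=\PP^1$, $m=2$ and $a\geq4$, and let $\nu$ give the variables $X_0,X_1,X_2$ the weights $-u$, $0$, $(a-1)u$. The monomials of negative weight are $X_0^iX_1^{a-i}$ with $1\leq i\leq a$, so
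$$\varphi(\nu)=2au-\tfrac12a(a+1)u=-\tfrac12a(a-3)u.$$
A general section of the corresponding split bundle defines a smooth surface. This follows from Bertini's theorem away from $X_1=X_2=0$, and along that curve from the constant coefficient of $X_0^{a-1}X_2$. As $u\to\infty$, these surfaces form a family of dimension $e+\frac12a(a-3)u+O(1)$, while $\mathrm{disc}(d)\to\infty$.
\end{remark}

\begin{remark}
The stable Betti numbers can be computed from the topological model. For example, take $G$ and $V$ as in the last proof, $U=V\smallsetminus\{0\}$ and $v=\binom{m+a}{m}$. The rational homotopy groups of $U\times_GEG$ lie in degrees $2,4,\dots,2m+2$ and $2v-1$. So, outside the thin set, the flat families of hypersurfaces over $\PP^1$ with one prescribed fibre have the stable Poincar\'e series
$$\frac{1+t^{2v-3}}{(1-t^2)(1-t^4)\cdots(1-t^{2m})}.$$
\end{remark}

\end{document}
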